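# Spherical automorphic eigenfunctions of exponential growth in higher rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A basic question about the definition of an automorphic form is whether its growth condition is needed. Let $G$ be a semisimple real matrix group with maximal compact subgroup $K$, put $X=G/K$, and let $\Gamma$ be an irreducible non-uniform lattice in $G$. The $G$-invariant differential operators on $X$ form a commutative algebra $\mathcal D(X)$. Given a character $\chi$ of this algebra, write $\mathcal E(\Gamma,\chi)$ for the space of smooth $\Gamma$-invariant functions $\phi$ on $X$ with $\Omega\phi=\chi(\Omega)\phi$ for all $\Omega\in\mathcal D(X)$. Such a function has *moderate growth* if $|\phi(g)|\ll\|g\|^A$ for some $A$. The eigenfunctions of moderate growth form a space of finite dimension, by a theorem of Harish-Chandra [3].

In rank one the growth condition cannot be dropped, as the modular $j$-function shows. Niebur [11] constructed exponentially growing eigenfunctions on hyperbolic surfaces as Poincaré series, and Miatello and Wallach [8] extended the construction to groups of rank one. On the other hand, Koecher [6] proved that holomorphic Siegel modular forms of degree at least two need no condition at infinity.

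Miatello and Wallach conjectured that moderate growth is automatic whenever $G$ has real rank at least two, and they verified this for certain lattices in products of rank one groups. Miller and Trinh [9] treated $SL_3(\mathbb Z)\backslash SL_3(\mathbb R)/SO(3)$. They showed that an eigenfunction of at most exponential growth, with eigenvalues in general position, has no growing Whittaker functions in its Fourier expansion.

The conjecture was made for arbitrary $K$-types. Its basic case is the spherical one, which concerns the spaces $\mathcal E(\Gamma,\chi)$. In this paper we show that even the spherical case is false, for simple groups of every rank at least two.

We consider two families of groups. In each, $\mathbf G$ is the isometry group, viewed over $\mathbb Q$, of a non-degenerate form $(\cdot,\cdot)$ on a right vector space $V$ over a division algebra $D$, and $G=\mathbf G(\mathbb R)$.

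(i) $D$ is an imaginary quadratic field and the form is alternating, so that $G=Sp_{2r}(\mathbb C)$. We assume that $r\ge2$.

(ii) $D$ is a definite quaternion algebra over $\mathbb Q$ and the form is hermitian, so that $G=Sp(p,q)$. We assume that $r=\min(p,q)\ge2$.

In both cases $X$ is an irreducible symmetric space of rank $r$.

**Theorem 1.** *Let $\mathbf G$ be as in* (i) *or* (ii). *There are an arithmetic lattice $\Gamma\subset\mathbf G(\mathbb Q)$ and distinct characters $\chi_s$ of $\mathcal D(X)$, indexed by $s$ in a right half-plane, with the following properties. Each $\mathcal E(\Gamma,\chi_s)$ has an infinite-dimensional subspace whose non-zero elements satisfy*

$$|\phi(g)|\le\exp\big(O_\phi(\|g\|^2)\big)$$

*and do not have moderate growth. Moreover, for every positive continuous function $\Psi$ on $\Gamma\backslash X$, some element of $\mathcal E(\Gamma,\chi_s)$ is not $O(\Psi)$. In case* (ii) *we may take $\Gamma$ to be a congruence subgroup.*

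For example, the conjecture fails for functions on $Sp_4(\mathbb C)/K$ invariant under a subgroup of finite index in $Sp_4(\mathbb Z[i])$.

We obtain Theorem 1 by prescribing the behavior of the eigenfunctions in one cusp. The space $V$ is isotropic; in case (ii) this is Meyer's theorem for the rational quadratic form $(v,v)$. Choose isotropic vectors $e,e'$ with $(e,e')=1$, and let $W$ be their orthogonal complement. The stabilizer of the vector $e$ in $G$ is $J=N\rtimes M$, where $N$ is two-step nilpotent and $M$ is the isometry group of $W_{\mathbb R}$. For $t>0$ let $a_t\in G$ multiply $e$ by $t$, multiply $e'$ by $t^{-1}$, and fix $W$.

**Proposition 2.** *There is an arithmetic lattice $\Gamma$, congruence in case* (ii), *and there are constants $b>0$, $c$ and $\sigma_0$, such that the following holds. For $\operatorname{Re}s>\sigma_0$ there are distinct characters $\chi_s$ and functions $\phi_1,\phi_2,\ldots\in\mathcal E(\Gamma,\chi_s)$ with $|\phi_k(g)|\le\exp(O_{k,s}(\|g\|^2))$. The limit*

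$$\lim_{T\to\infty}T^{-c}e^{-bk^2T^2}\phi_k(ha_T)$$

*exists for every $h\in J$, and for each $k$ it is non-zero for some $h$.*

As in [11] and [8], the $\phi_k$ are Poincaré series. The difficulty in higher rank is to find a function to sum. It must solve $r$ differential equations at once, grow exponentially in $t$, and yet be under control along the unbounded directions of the horospheres $Ja_tK$. We find such a function by separating variables in all the equations simultaneously.

To state this, we fix a Euclidean norm $|\cdot|$ on $V_{\mathbb R}$. Complete $e,e'$ to a $D_{\mathbb R}$-basis by a basis of $W_{\mathbb R}$, taken symplectic in case (i) and orthogonal with norms $\pm1$ in case (ii), and declare this basis orthonormal. Let $K$ be the subgroup of $G$ preserving the norm, let $K_M=K\cap M$, and let $\|g\|=\|g^{-1}\|$ be the operator norm. Every point of $X$ has the form $gK=ha_tK$. Here $t=|g^{-1}e|^{-1}$, and $h\in J$ is unique up to right multiplication by $K_M$. For functions $\Theta$ on $J/K_M$ and $F$ on $(0,\infty)$, we write $\Theta F$ for the function $ha_tK\mapsto\Theta(h)F(t)$.

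Let $\mathcal O$ be an order in $D$, and put $L=e\mathcal O\oplus L_W\oplus e'\mathcal O$, where $L_W$ is a $\mathbb Z$-lattice in $W$ to be chosen in §3. Let $\Gamma(\ell)$ consist of the elements of $\mathbf G(\mathbb Q)$ which preserve $L$ and act trivially on $L/\ell L$. Finally, put

$$d=\dim_{\mathbb Q}D,\qquad w=\dim_{\mathbb Q}W,\qquad \eta(m)=\min_{0\ne\lambda\in L_W}|m^{-1}\lambda|\quad(m\in M).$$

**Theorem 3.** *There are a subgroup $\Gamma$ of finite index in $\Gamma(3)$, congruence in case* (ii), *and a non-zero smooth function $\Theta$ on $J/K_M$ with these properties.*

(a) *We have $\Theta(a_k\gamma a_k^{-1}h)=\Theta(h)$ for all $h\in J$, all $\gamma\in\Gamma\cap J$ and all integers $k\ge1$.*

(b) *We have $|\Theta(nm)|\ll1+\eta(m)^{-w/2}$ for $n\in N$ and $m\in M$.*

(c) *For every $\Omega\in\mathcal D(X)$ there is a polynomial $\Omega^\flat$ in $t$ and $t\,d/dt$ such that $\Omega(\Theta F)=\Theta\,(\Omega^\flat F)$ for all smooth $F$. For the suitably scaled Laplacian $\Delta$ we have*

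$$\Delta^\flat=\Big(t\frac d{dt}\Big)^2-2\rho\,t\frac d{dt}-\alpha_0-\alpha_1t^2-4b^2t^4,$$

*with constants $\rho,b>0$ and $\alpha_0,\alpha_1\ge0$.*

The function $\Theta$ is a theta series. What is special about our two families is that the Weil representation of $M$ has exactly one $K_M$-fixed vector up to scalars. This gives (c) without any computation of the higher order operators. Radial differential equations for Fourier–Jacobi models have been studied before, notably by Hirano [5] for $Sp_4(\mathbb R)$. Our argument says nothing about $SL_n(\mathbb Z)$, and so it leaves untouched the case considered in [9].

## 2. From Theorem 3 to Proposition 2 and Theorem 1

*Proof of Proposition 2.* Take $\Gamma$, $\Theta$, $\rho$ and $b$ from Theorem 3, and put

$$\sigma_0=\max\big(\rho,\ \dim_{\mathbb Q}V+dw/2\big).$$

Let $\sigma=\operatorname{Re}s>\sigma_0$. Implied constants may depend on $s$ and $k$.

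Consider the ordinary differential equation

$$\Delta^\flat F=\big(s(s-2\rho)-\alpha_0\big)F.\tag{2.1}$$

A series $t^s\sum_{j\ge0}c_jt^j$ solves it precisely when

$$j(j+2s-2\rho)c_j=\alpha_1c_{j-2}+4b^2c_{j-4}\qquad(j\ge1),$$

where coefficients of negative index are zero. Since $\sigma>\rho$, such a solution is determined by $c_0$. The solution with $c_0=1$ is given by Kummer's function:

$$F_s(t)=t^se^{-bt^2}\,{}_1F_1\Big(\frac{s-\rho+1}2+\frac{\alpha_1}{8b};\ s-\rho+1;\ 2bt^2\Big).$$

Both parameters have positive real part, and for such parameters

$${}_1F_1(u;v;y)\sim\frac{\Gamma(v)}{\Gamma(u)}\,e^yy^{u-v}\qquad(y\to\infty).$$

Hence, with $c=\rho-1+\alpha_1/(4b)$ and some $C_s\neq0$,

$$F_s(t)\sim C_st^ce^{bt^2}\quad(t\to\infty),\qquad |F_s(t)|\ll t^\sigma e^{2bt^2}\quad(t>0).\tag{2.2}$$

Let $\Omega\in\mathcal D(X)$. Since $\Omega$ commutes with $\Delta$ and $\Theta\ne0$, the operator $\Omega^\flat$ commutes with $\Delta^\flat$. So $\Omega^\flat F_s$ solves (2.1). As $\Omega^\flat$ is a polynomial in $t$ and $t\,d/dt$, this solution is again $t^s$ times a power series. It is therefore a multiple of $F_s$, say $\chi_s(\Omega)F_s$. Thus $f=\Theta F_s$ satisfies

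$$\Omega f=\chi_s(\Omega)f\qquad\text{for all }\Omega\in\mathcal D(X).$$

The characters $\chi_s$ are distinct, because $\chi_s(\Delta)=s(s-2\rho)-\alpha_0$ is injective on $\operatorname{Re}s>\rho$.

The translate $f_k(g)=f(a_kg)$ has the same eigenvalues, and by (a) it is left invariant under $\Gamma\cap J$. Define

$$\phi_k(x)=\sum_{\gamma\in(\Gamma\cap J)\backslash\Gamma}f_k(\gamma x)\qquad(x\in G).\tag{2.3}$$

To estimate a term, write $\gamma x=nma_t\kappa$ with $n\in N$, $m\in M$ and $\kappa\in K$. The vector $v=\gamma^{-1}e$ lies in $L\setminus\{0\}$ and determines the coset of $\gamma$. We have

$$t=|x^{-1}v|^{-1}\le\|x\|/|v|\ll\|x\|.\tag{2.4}$$

We next bound $\eta(m)$ from below. Let $0\ne\lambda\in L_W$, and consider the lattice $(\gamma x)^{-1}(e\mathcal O\oplus\mathbb Z\lambda)$ of rank $d+1$. Its sublattice $(\gamma x)^{-1}e\mathcal O$ has covolume a constant times $t^{-d}$. Since $n^{-1}\lambda\in\lambda+eD_{\mathbb R}$, the distance from $(\gamma x)^{-1}\lambda$ to the real span of that sublattice is $|m^{-1}\lambda|$. So the whole lattice has covolume a constant times $t^{-d}|m^{-1}\lambda|$.

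On the other hand, this lattice is the image under $x^{-1}$ of a sublattice of $L$. Its covolume is therefore $\gg\|x\|^{-d-1}$, and we conclude that

$$\eta(m)\gg t^d\|x\|^{-d-1}.$$

Now $a_k\gamma x=n'ma_{kt}\kappa$ with $n'\in N$. Combining the last bound with (b), (2.2) and (2.4), we get

$$|f_k(\gamma x)|\ll\|x\|^{(d+1)w/2}\,t^{\tau}e^{2bk^2t^2},\qquad\text{where }\tau=\sigma-dw/2.$$

Since $\tau>\dim_{\mathbb Q}V$, the sum of $|v|^{-\tau}$ over $L\setminus\{0\}$ converges. By (2.4), the cosets with $t\le R$ therefore contribute to (2.3), in absolute value,

$$\ll\|x\|^Ae^{2bk^2R^2},\qquad\text{where }A=\tau+(d+1)w/2.\tag{2.5}$$

Again by (2.4), all cosets are included when $R$ is a suitable constant times $\|x\|$. Thus (2.3) converges absolutely and locally uniformly, and $|\phi_k(x)|\le\exp(O(\|x\|^2))$. The sum is $\Gamma$-invariant and satisfies $\Omega\phi_k=\chi_s(\Omega)\phi_k$ as a distribution. It is smooth because $\Delta$ is elliptic, and so $\phi_k\in\mathcal E(\Gamma,\chi_s)$.

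Finally, fix $h\in J$ and take $x=ha_T$ with $T\ge1$. Suppose first that $v=\gamma^{-1}e$ lies in $eD$, say $v=eu$. Then $u$ is a unit of $\mathcal O$ and $u\in1+3\mathcal O$. As $|u-1|\le2$, we must have $u=1$, and so $\gamma$ is in the identity coset.

Every other $v$ has non-zero image in $V_{\mathbb R}/eD_{\mathbb R}$. In this quotient the image of $h^{-1}L$ is a lattice, and $a_T^{-1}$ does not decrease lengths. Hence $t\ll_h1$ for all cosets but the identity, and (2.5) gives

$$\phi_k(ha_T)=\Theta(a_kha_k^{-1})F_s(kT)+O_h(T^A).$$

By (2.2) the limit in the Proposition equals $C_sk^c\,\Theta(a_kha_k^{-1})$, which is non-zero for some $h$. ∎

*Proof of Theorem 1.* Let $\phi=\sum_{j\le k}z_j\phi_j$ with $z_k\ne0$, and choose $h$ for which the $k$-th limit in Proposition 2 is non-zero. The terms with $j<k$ are of smaller order, so $|\phi(ha_T)|\gg T^ce^{bk^2T^2}$ for large $T$. As $\|ha_T\|\ll_hT$, the function $\phi$ does not have moderate growth. In particular the $\phi_j$ are linearly independent, and their span is the required subspace.

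Give $\mathcal E=\mathcal E(\Gamma,\chi_s)$ the topology of locally uniform convergence. By elliptic estimates it is a Fréchet space in which the set $S=\{\phi:|\phi|\le\Psi\}$ is compact. If every element were $O(\Psi)$, then $\mathcal E=\bigcup_{j\ge1}jS$, and Baire's theorem would give $S$ an interior point. Then $\mathcal E$ would be locally compact, hence finite-dimensional, contrary to what we have just shown. ∎

## 3. Lemmas needed for Theorem 3

We first recall the facts about the Weil representation that we shall use; see [12], [1, Chapters 1 and 4] and [10, §II.5].

Let $(U,B)$ be a rational symplectic space of dimension $2l$, and let $\Lambda$ be the lattice spanned by a symplectic basis. The Heisenberg group is $U_{\mathbb R}\times\mathbb R$ with the law

$$(u,z)(u',z')=\big(u+u',\,z+z'+\tfrac12B(u,u')\big).$$

Its Schrödinger representation on $L^2(\mathbb R^l)$, with central character $e^{2\pi iz}$, extends to a unitary representation $\omega_U$ of its semidirect product with the metaplectic double cover of $Sp(U_{\mathbb R})$. This representation acts smoothly on Schwartz functions. For a Schwartz function $\varphi$ put

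$$\vartheta_U(\varphi)=\sum_{y\in\mathbb Z^l}\varphi(y).$$

**(W1)** The functional $\vartheta_U$ is invariant under $2\Lambda\times\mathbb Z$. A lift of any element of $Sp(\Lambda)$ congruent to $1$ modulo $2$ multiplies $\vartheta_U$ by an eighth root of unity.

**(W2)** A compact subgroup of $Sp(U_{\mathbb R})$ commutes with some complex structure $I$ for which $B(u,Iu')$ is an inner product. In the corresponding Fock model, $\omega_U$ acts on entire functions on $U_{\mathbb R}$. The inverse image of the compact subgroup acts by linear substitutions, twisted by a character. The constant function $1$ corresponds to a Schwartz function $\varphi_0$ of norm one, and

$$|\langle\omega_U(u,0)\varphi_0,\varphi_0\rangle|=e^{-\pi B(u,Iu)/2}.$$

We apply these facts to $U=V$ and $U=W$. Let $D_0$ be $D$ in case (i), and the space of pure quaternions in case (ii). Fix a non-zero $\iota\in D_0$ and put

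$$B(u,v)=\operatorname{Tr}\big(\iota\,(u,v)\big),$$

where $\operatorname{Tr}$ is the trace, or reduced trace, to $\mathbb Q$. This is a $\mathbf G$-invariant symplectic form on $V$, and $V$ is the $B$-orthogonal sum of $eD\oplus e'D$ and $W$. Choose symplectic bases of these two summands. Let $L_W$ be the lattice spanned by the basis of $W$, and let $\Lambda_V$ be the lattice spanned by both bases.

The groups $G$ and $M$ are connected and simply connected, since their maximal compact subgroups are products of compact symplectic groups. They therefore lift to the metaplectic groups of $V_{\mathbb R}$ and $W_{\mathbb R}$. In this way $\omega_V$ becomes a representation of $G$, and $\omega_W$ becomes a representation of $M$.

The Lie algebra of $N$ is $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$, where $\operatorname{Ad}(a_t)$ acts on $\mathfrak n_j$ by $t^j$. There are rational identifications $\mathfrak n_1=W_{\mathbb R}$ and $\mathfrak n_2=D_{0,\mathbb R}$ under which $[u,v]=(u,v)-(v,u)$. The group $M$ acts in the standard way on $\mathfrak n_1$ and trivially on $\mathfrak n_2$.

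Applying the linear form $z\mapsto\frac12\operatorname{Tr}(\iota z)$ to $\mathfrak n_2$, we obtain a rational $M$-equivariant homomorphism from $N$ onto the Heisenberg group of $W$. Under it, conjugation by $a_t$ becomes $(u,z)\mapsto(tu,t^2z)$. So $\omega_W$ gives a unitary representation of $J=N\rtimes M$, which we denote by $\omega$. Let $\varphi_0$ be the vector that (W2) attaches to the compact group $K_M$.

**Lemma 3.1.** *The $K_M$-fixed vectors of $\omega$ are exactly the multiples of $\varphi_0$.*

*Proof.* The group $K_M$ is connected and semisimple, so the twisting character in (W2) is trivial on it. We must show that every $K_M$-invariant entire function on $(W_{\mathbb R},I)$ is constant.

In case (i), $K_M$ is the compact symplectic group of rank $r-1$, which is transitive on the spheres in $W_{\mathbb R}=\mathbb C^{2r-2}$. In case (ii), $K_M=Sp(p-1)\times Sp(q-1)$. Here $W_{\mathbb R}=W_1\oplus W_2$, and each factor is transitive on the spheres of one summand and fixes the other pointwise. Each summand is the fixed space of one factor, so both are stable under $I$.

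By transitivity, the invariant quadratic form $B(u,Iu)$ is a multiple of $|u|^2$ on $W_{\mathbb R}$ in case (i), and on each $W_j$ in case (ii). The rotations $e^{\theta I}$ preserve this form, and hence they preserve every $K_M$-orbit. An invariant entire function is thus unchanged by these rotations, and so its Taylor series has only a constant term. ∎

**Lemma 3.2.** *There is a subgroup $\Gamma$ of finite index in $\Gamma(3)$, congruence in case* (ii), *such that*

$$\vartheta_W\circ\omega(a_k\gamma a_k^{-1})=\vartheta_W$$

*for all $\gamma\in\Gamma\cap J$ and all integers $k\ge1$.*

*Proof.* Choose a multiple $\ell_0$ of $3$ such that $\Gamma(\ell_0)$ preserves $\Lambda_V$ and acts trivially on $\Lambda_V/2\Lambda_V$. By (W1) there is a character $\epsilon$ of $\Gamma(\ell_0)$ with $\epsilon^8=1$ and

$$\vartheta_V\circ\omega_V(\gamma)=\epsilon(\gamma)\vartheta_V.$$

With respect to $V=(eD\oplus e'D)\oplus W$ we have $\omega_V(m)=1\otimes\omega_W(m)$ for $m\in M$. Indeed, the two sides differ by a continuous character of $M$, and such a character is trivial. Since $\vartheta_V$ is also a tensor product, it follows that

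$$\vartheta_W\circ\omega(m)=\epsilon(m)\vartheta_W\qquad(m\in\Gamma(\ell_0)\cap M).\tag{3.1}$$

For $n\in N$, both $\log n$ and $\exp(\frac18\log n)-1$ are polynomials in $n-1$ with rational coefficients and no constant term. So for a suitable multiple $\ell$ of $\ell_0$, every $n\in\Gamma(\ell)\cap N$ has two properties. Its image in the Heisenberg group lies in $2L_W\times\mathbb Z$. It is also the eighth power of an element of $\Gamma(\ell_0)$, so that $\epsilon(n)=1$.

Put $\Gamma=\Gamma(\ell)\cap\ker\epsilon$, and let $\gamma=nm\in\Gamma\cap J$. The element $m$ fixes $e$ and $e'$, and acts on $W$ as $\gamma$ acts on $e^\perp/eD$. Because $L$ is a direct sum, this shows that $m\in\Gamma(\ell)$, and so also $n\in\Gamma(\ell)$. Hence $\epsilon(m)=\epsilon(\gamma)=1$, and $m$ fixes $\vartheta_W$ by (3.1).

Now $a_k\gamma a_k^{-1}=(a_kna_k^{-1})m$. The image of $a_kna_k^{-1}$ still lies in $2L_W\times\mathbb Z$, and so by (W1) it too fixes $\vartheta_W$.

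It remains to show that in case (ii) the character $\epsilon$ is trivial on a congruence subgroup. Let $E=\mathbb Q(\iota)$. Composing $(\cdot,\cdot)$ with the orthogonal projection $D\to E$ gives an $E$-hermitian form $(\cdot,\cdot)_E$ on $V$, and $B=\operatorname{Tr}_{E/\mathbb Q}(\iota(\cdot,\cdot)_E)$. So $\mathbf G$ lies in the unitary group of this form.

The adelic Weil representation restricts to a genuine representation of such a unitary group, which may be chosen so that the rational points preserve the sum over $\mathbb Q^l$ (see [2, §3.1] and [7]). Its real component agrees with $\omega_V$ on $G$, since $G$ has no non-trivial characters. The indicator function of $\widehat{\mathbb Z}^{\,l}$ is fixed by a compact open subgroup of $\mathbf G(\mathbb A_f)$. If $\gamma\in\Gamma(\ell_0)$ lies in that subgroup, then the invariance of the sum, applied to $\varphi\otimes1_{\widehat{\mathbb Z}^l}$, says that $\epsilon(\gamma)=1$. ∎

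**Lemma 3.3.** *For $n\in N$ and $m\in M$ we have*

$$|\vartheta_W(\omega(nm)\varphi_0)|^2\ll1+\eta(m)^{-w}.$$

*Proof.* Here $l=w/2$. For a Schwartz function $\varphi$, Poisson summation gives

$$|\vartheta_W(\varphi)|^2=\sum_{u,y\in\mathbb Z^l}\varphi(y+u)\overline{\varphi(y)}=\sum_{u,v\in\mathbb Z^l}\int_{\mathbb R^l}\varphi(y+u)\overline{\varphi(y)}e^{2\pi iv\cdot y}\,dy.$$

The right side is at most $\sum_{\lambda\in L_W}|\langle\omega_W(\lambda,0)\varphi,\varphi\rangle|$.

Take $\varphi=\omega(nm)\varphi_0$. Conjugation by $(nm)^{-1}$ takes $(\lambda,0)$ to $(m^{-1}\lambda,z)$ for some $z$. So (W2) bounds the last sum by

$$\sum_{\lambda\in L_W}\exp(-c'|m^{-1}\lambda|^2)$$

with a constant $c'>0$. The points $m^{-1}\lambda$ are $\eta(m)$-separated in a Euclidean space of dimension $w$. Hence each unit ball contains $\ll1+\eta(m)^{-w}$ of them, and the Lemma follows. ∎

## 4. Proof of Theorem 3

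Take $\Gamma$ from Lemma 3.2, and define

$$\Theta(h)=\vartheta_W(\omega(h)\varphi_0)\qquad(h\in J).$$

This function is smooth, and it is right $K_M$-invariant by Lemma 3.1. Up to factors of modulus one, its values on $N$ are the sums

$$\sum_{y\in\mathbb Z^l}\varphi_0(y+u)e^{2\pi iv\cdot y}\qquad(u,v\in\mathbb R^l).$$

The mean of such a sum over $v\in[0,1]^l$ is $\varphi_0(u)$, so $\Theta\ne0$. Parts (a) and (b) are Lemmas 3.2 and 3.3. We prove (c) in two steps.

### Step 1: Separation of variables

Let $\mathfrak g$, $\mathfrak k$, $\mathfrak m$ and $\mathfrak j$ be the Lie algebras of $G$, $K$, $M$ and $J$. Write $a_t=\exp(H\log t)$, and put $\mathfrak s=\mathfrak j\oplus\mathbb RH$. Then $\mathfrak g=\mathfrak s+\mathfrak k$. We let the complex enveloping algebra $U(\mathfrak g)$ act on functions on $G$ by differentiation on the right.

Every $\Omega\in\mathcal D(X)$ is given by a $K$-invariant element $u\in U(\mathfrak g)$; see [4, Chapter II]. By the Poincaré–Birkhoff–Witt theorem, $u$ is congruent modulo $U(\mathfrak g)\mathfrak k$ to some $u'\in U(\mathfrak s)$. The elements $u$ and $u'$ have the same effect on right $K$-invariant functions. The group $K_M$ fixes $u$ and preserves both $U(\mathfrak s)$ and $U(\mathfrak g)\mathfrak k$. After averaging, we may therefore suppose that it fixes $u'$.

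There is a unique finite expansion

$$u'=\sum_{i,j\ge0}u_{ij}H^j,\qquad u_{ij}\in U(\mathfrak j),\quad\operatorname{Ad}(a_t)u_{ij}=t^iu_{ij}.$$

Since $K_M$ commutes with $a_t$, it fixes each $u_{ij}$. The vector $d\omega(u_{ij})\varphi_0$ is then $K_M$-fixed, so by Lemma 3.1 it equals $c_{ij}\varphi_0$ for some constant $c_{ij}$. Consequently

$$(u_{ij}\Theta)(h)=\vartheta_W\big(\omega(h)\,d\omega(u_{ij})\varphi_0\big)=c_{ij}\Theta(h).$$

At the point $ha_t$, the element $H$ acts as $t\,d/dt$, and $u_{ij}$ acts as $t^iu_{ij}$ in the variable $h$. Therefore

$$\Omega(\Theta F)(ha_t)=\Theta(h)\sum_{i,j\ge0}c_{ij}\,t^i\Big(t\frac d{dt}\Big)^jF(t).\tag{4.1}$$

This is the first assertion of (c).

### Step 2: The Laplacian

Write $Y^*$ for the adjoint of $Y$ with respect to our norm. Then $\mathfrak k$ consists of the skew-adjoint elements of $\mathfrak g$, and we let $\mathfrak p$ be the space of self-adjoint ones. Scale the Killing form $\langle\cdot,\cdot\rangle$ so that $\langle H,H\rangle=1$.

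Choose an orthonormal basis $\{Y_j\}$ of $\mathfrak m\cap\mathfrak p$. Choose a basis $\{X_i\}$ of $\mathfrak n$, with each $X_i$ in $\mathfrak n_1$ or $\mathfrak n_2$, such that $\langle X_i,X_j^*\rangle=\frac12\delta_{ij}$. The elements $H$, $Y_j$ and $X_i+X_i^*$ form an orthonormal basis of $\mathfrak p$, and $\Delta$ is the sum of their squares.

Since $X_i-X_i^*\in\mathfrak k$, we have

$$(X_i+X_i^*)^2\equiv4X_i^2-2[X_i,X_i^*]\pmod{U(\mathfrak g)\mathfrak k}.$$

The element $\sum_i[X_i,X_i^*]$ is self-adjoint and commutes with $H$, so it lies in $\mathbb RH\oplus(\mathfrak m\cap\mathfrak p)$. Its pairing with any $Y$ in that space is $\frac12\operatorname{tr}(\operatorname{ad}Y|_{\mathfrak n})$, and this trace vanishes on the semisimple algebra $\mathfrak m$. So the element equals $\rho H$, where $2\rho=\dim\mathfrak n_1+2\dim\mathfrak n_2$. Thus

$$\Delta\equiv H^2-2\rho H+\sum_jY_j^2+4\sum_{X_i\in\mathfrak n_1}X_i^2+4\sum_{X_i\in\mathfrak n_2}X_i^2\pmod{U(\mathfrak g)\mathfrak k}.$$

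The three sums are $K_M$-invariant, and have degrees $0$, $2$ and $4$ under $\operatorname{Ad}(a_t)$. By Lemma 3.1 each acts on $\varphi_0$ by a scalar. These scalars are non-positive, since unitarity gives

$$\langle d\omega(Y)^2\varphi_0,\varphi_0\rangle=-\|d\omega(Y)\varphi_0\|^2\qquad(Y\in\mathfrak j).$$

The last scalar is strictly negative, because the center of $N$ acts by a non-trivial character. Writing the three contributions as $-\alpha_0$, $-\alpha_1$ and $-4b^2$, we obtain the formula for $\Delta^\flat$ from (4.1). This proves Theorem 3. ∎
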